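# A topologically simple commutative radical Banach algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite-dimensional commutative Banach algebra in which every nonzero principal ideal is dense. This solves the closed ideal problem for commutative Banach algebras. The algebra is generated by one quasinilpotent element, has a contractive approximate identity, and is isometrically an algebra of Hilbert space operators. We deduce that there is an infinite-dimensional commutative unital $B_0$-algebra with no nontrivial closed ideals.

## 1. Introduction

All algebras are complex. A Banach algebra $A$ is *topologically simple* if $A^2\ne0$ and its only closed ideals are $0$ and $A$. The *closed ideal problem* asks whether there is a topologically simple commutative Banach algebra other than $\mathbb C$; see Esterle [8] and Dales [5]. By Gelfand theory, such an algebra must be radical. Topologically simple radical algebras also occur as the obstruction in Cusack's work on automatic continuity [4]. To my knowledge no example was known, commutative or not.

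### Previous results

- Enflo [7] and Read [13] constructed operators on Banach spaces with no nontrivial closed invariant subspace, and Read [14] gave a quasinilpotent example. Recent preprints give counterexamples on Hilbert space [3], including quasinilpotent ones there and on reflexive $L^p$ spaces [16, 17]. These results produce topologically irreducible *modules* over commutative Banach algebras. The closed ideal problem requires the module to be the algebra itself, so the approximations must hold in a submultiplicative norm.
- Atzmon [1] constructed an infinite-dimensional complete commutative unital locally convex algebra with no nontrivial closed ideals. It is not metrizable. Żelazko asked whether a completely metrizable example exists; see [15].
- In the other direction, Lomonosov's theorem [11] excludes an infinite-dimensional example in which some nonzero multiplication operator is compact. Further partial results are in [8].

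### New results

**Theorem 1.** *There is an infinite-dimensional commutative Banach algebra $A$ with the following properties.*

1. *$\overline{xA}=A$ for every nonzero $x\in A$. In particular, $A$ is topologically simple.*
2. *$A$ is generated by one quasinilpotent element, is radical, and has no zero divisors.*
3. *$A$ has a sequential approximate identity of norm at most $1$.*
4. *$A$ is isometrically a closed ideal in a quotient of a uniform algebra. Hence it is isometrically isomorphic to a norm-closed algebra of operators on a Hilbert space.*

A *$B_0$-algebra* is a Fréchet space with a jointly continuous associative multiplication. The next statement answers Żelazko's question.

**Corollary 2.** *There is an infinite-dimensional commutative unital $B_0$-algebra $E$ whose only closed ideals are $0$ and $E$.*

### Method and credit

The starting point is Menet's construction of operators without invariant subspaces on Fréchet spaces [12], which builds on Read and on Goliński–Przestacki [9]. Menet uses a hierarchy of seminorms and a sequence of levels $N_n$ that visits each level infinitely often. At stage $n$, the cyclic vector is split into a term of high valuation and a term that is negligible at level $N_n$. Division in a truncated polynomial ring, together with compactness, handles the initial part of any nonzero vector. The estimate for the remainder depends on the level but not on the stage.

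In [12] the seminorms increase and are inequivalent. Here we use a *decreasing* hierarchy of *equivalent* algebra norms, in which the generator becomes smaller and smaller. Nilpotence at each finite stage makes this possible. The main step, Proposition 5, performs the splitting while preserving submultiplicativity and all the equivalence constants.

Two other ideas are borrowed. Constructing a norm on polynomials as a limit, while retaining fixed bounds on approximate quotients, goes back to Enflo [7]. The device that produces the approximate identity is suggested by Johnson's almost multiplicative functionals on the Volterra algebra [10]. I know [3, 16, 17] only through their announced results. Nothing from them is used, and I make no claim about overlap of techniques.

The proof of parts 1–3 is self-contained. Part 4 and Corollary 2 each use one classical theorem, stated where it is needed.

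## 2. Ladders and requirements

In Sections 2 and 3, algebras are commutative and unital, and homomorphisms are unital.

Call a seminorm $p$ on an algebra *admissible* if
$$p\big(P(x_1,\dots,x_m)\big)\le \max_{|\lambda_1|,\dots,|\lambda_m|\le1}|P(\lambda_1,\dots,\lambda_m)|$$
for every polynomial $P$ and all $x_1,\dots,x_m$ with $p(x_i)<1$. Taking $P=1$ gives $p(1)\le1$. Taking $P=\lambda_1\lambda_2$ and rescaling shows that $p$ is submultiplicative. A reader interested only in parts 1–3 may take these two consequences as the definition.

**Lemma 3.** *The modulus on $\mathbb C$ is admissible. Admissibility is preserved by composition with homomorphisms, by suprema that are finite at each point, and by pointwise limits. If $q$ is admissible and $\pi$ is a surjective homomorphism, then the quotient seminorm $\bar q(x)=\inf\{q(X):\pi X=x\}$ is admissible.*

*Proof.* If $p=\lim p_n$ and $p(x_i)<1$ for $i\le m$, then $p_n(x_i)<1$ for all $i\le m$ and all large $n$. If $\bar q(x_i)<1$, then $x_i$ has a lift $X_i$ with $q(X_i)<1$, and $P(X_1,\dots,X_m)$ lifts $P(x_1,\dots,x_m)$. The other assertions are immediate. ∎

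Let $\mathcal P=\mathbb C[z]$. A subset of $\mathcal P$ is *bounded* if the degrees and the coefficients of its members are bounded.

**Definition.** A *ladder* of height $n\ge0$ and order $d\ge2$ is a sequence
$$p_0\ge p_1\ge\dots\ge p_n$$
of admissible seminorms on $\mathcal P$, each with kernel exactly $z^d\mathcal P$, such that $p_k(z)\le2^{-k}$ for $0\le k\le n$.

Thus the $p_k$ are norms on the finite-dimensional algebra $\mathcal P/z^d\mathcal P$. Since $fz^{d-1}\equiv f(0)z^{d-1}$ modulo $z^d$, submultiplicativity gives
$$|f(0)|\le p_k(f)\qquad(f\in\mathcal P).\tag{1}$$

**Lemma 4.** *Every ladder $p_0,\dots,p_n$ extends to a ladder $p_0,\dots,p_{n+1}$.*

*Proof.* Put $s=2^{-n-1}$. On $\mathbb C[z,\lambda]$ define
$$q(F)=\sup_{|\lambda|\le s}p_n\big(F(\cdot,\lambda)\big).$$
Let $p_{n+1}$ be the quotient seminorm of $q$ under the homomorphism $F\mapsto F(z,z)$. It is admissible by Lemma 3. Also $p_{n+1}\le p_n$ and $p_{n+1}(z)\le q(\lambda)\le s$.

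If $F=\sum_i f_i(z)\lambda^i$, Cauchy's estimates give $p_n(f_i)\le s^{-i}q(F)$. We have $p_n(z^i)\le1$ for all $i$, and $p_n(z^i)=0$ for $i\ge d$. Hence
$$p_n\big(F(z,z)\big)\le q(F)\sum_{i<d}s^{-i}.$$
So $p_{n+1}$ and $p_n$ have the same kernel. ∎

**Definition.** A *requirement* is a quadruple $(h,k,\rho,C)$, where $h\in\mathcal P$, $k\ge0$ is an integer, $\rho\ge0$ and $C>0$. A ladder of height at least $k$ *meets* it if, for every $x\in\mathcal P$ with $p_k(x-h)<\rho$, there is $y\in z\mathcal P$ such that
$$p_0(y)\le C\qquad\text{and}\qquad p_0(xy-z)\le2^{1-k}.$$

The hypothesis uses the small seminorm $p_k$, while the conclusion uses the large seminorm $p_0$. Reducing modulo $z^d$, we may always take $\deg y<d$. A requirement with $\rho=0$ is vacuous.

## 3. The inductive step

**Proposition 5.** *Let $(p_k)_{k\le n}$ be a ladder that meets a finite set $\mathcal R$ of requirements. Let $0\le N\le n$, $g\in\mathcal P$ and $0<\varepsilon<1$, and let $\mathcal F\subset\mathcal P$ be bounded. Then there is a ladder $(p'_k)_{k\le n}$ such that:*

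- **(a)** *$|p'_0(f)-p_0(f)|\le\varepsilon$ for all $f\in\mathcal F$;*
- **(b)** *if $k\le n$, $L\ge1$ and $p_0\le Lp_k$, then $p'_0\le Lp'_k$;*
- **(c)** *it meets every requirement in $\mathcal R$;*
- **(d)** *it meets $(g,N,\tfrac12p_N(g),C_*)$ for some $C_*>0$;*
- **(e)** *some $e\in z\mathcal P$ satisfies $p'_0(e)\le1$ and $p'_0(ez-z)\le\varepsilon$.*

*Proof.* Let $d$ be the order of the given ladder. Put $r=1-\varepsilon$ and $\rho_*=\frac12p_N(g)$. We shall choose parameters $\sigma,\delta,D,\tau$, in that order.

### Step 1. Splitting the generator

Let $\mathcal Q=\mathbb C[t,v,u]$. Define homomorphisms $\alpha,\beta:\mathcal Q\to\mathcal P$ and $\iota:\mathcal P\to\mathcal Q$ by
$$\alpha F=F(0,r,z),\qquad \beta F=F(z,r,0),\qquad \iota f=f(t+u).$$
Then $\alpha\iota=\beta\iota=\mathrm{id}$. The variable $u$ will be a full-size copy of $z$, the variable $t$ a copy measured at level $N$, and $v$ an approximate unit.

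For $0<\sigma<1$ and $0\le k\le n$, put
$$w(F)=\max\{|F(t,v,u)|:\ |t|\le\sigma,\ |v|\le1,\ |u|\le\sigma\},$$
$$q_k(F)=\max\big\{p_k(\alpha F),\ p_{\max(k,N)}(\beta F),\ w(F)\big\}.$$
The $q_k$ are admissible, they decrease with $k$, and
$$q_k(\iota f)=\max\{p_k(f),w(\iota f)\}.\tag{2}$$

Let
$$\gamma=\sup\{|y(\lambda)|:\ |\lambda|\le\sigma,\ y\in z\mathcal P,\ \deg y<d,\ p_0(y)\le1\}.$$
The polynomials $y$ occurring here form a bounded set and vanish at $0$. Therefore $\gamma\to0$ as $\sigma\to0$. Also $w(\iota f)\to|f(0)|$ as $\sigma\to0$, uniformly for $f$ in bounded sets. Using (1), fix $\sigma$ so small that
$$2\sigma\le2^{-n},\qquad4\sigma\le\varepsilon,\qquad2\gamma\le1,\tag{3}$$
$$w(\iota f)\le p_0(f)+\varepsilon\qquad(f\in\mathcal F),\tag{4}$$
$$2\gamma C\big(\rho+w(\iota h)\big)+2\sigma\le2^{1-k}\qquad\big((h,k,\rho,C)\in\mathcal R\big).\tag{5}$$
Then fix $\delta>0$ so small that
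$$2\delta\big(p_0(f)+\varepsilon\big)\le\varepsilon\qquad(f\in\mathcal F),\tag{6}$$
$$\delta\big(2\rho_*+w(\iota g)\big)\le\tfrac12\rho_*\qquad\text{if }\rho_*>0.\tag{7}$$

### Step 2. Returning to one variable

For an integer $D\ge2$ and $0<\tau<1$, put $d'=d^2D$ and $S=\mathbb C[T]/(T^{d'})$. Define a surjective homomorphism $\pi:\mathcal Q\to S$ by
$$\pi t=T,\qquad\pi v=\tau^{-1}T^d,\qquad\pi u=\tau^{-D-1}T^{dD}.$$

**Claim.** *We can choose $D$ and $\tau$ so that, for every $G\in\mathcal Q$,*
$$\pi G=0\ \Longrightarrow\ p_0(\alpha G)\le\delta\,w(G),\tag{8}$$
$$\pi G\in T^{dD}S\ \Longrightarrow\ p_0(\beta G)\le\delta\,w(G).\tag{9}$$

By homogeneity we may assume $w(G)=1$. Write $G=\sum G_{abc}\,t^av^bu^c$. Cauchy's estimates give $|G_{abc}|\le\sigma^{-a-c}$. Put
$$\mu(a,b,c)=a+db+dDc,\qquad\ell(a,b,c)=b+(D+1)c.$$
For $0\le m<d'$, the coefficient of $T^m$ in $\pi G$ is the finite sum
$$\sum_{\mu(a,b,c)=m}\tau^{-\ell(a,b,c)}G_{abc}.\tag{10}$$

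Call a triple $(a,b,c)$ *reduced* if $a<d$ and $b<D$. For each $m$ there is exactly one reduced triple with $\mu=m$. Any other triple with $\mu=m$ is brought to it by finitely many carries
$$(a,b,c)\mapsto(a-d,b+1,c),\qquad(a,b,c)\mapsto(a,b-D,c+1).$$
Each carry preserves $\mu$ and increases $\ell$ by $1$. So in (10) the reduced triple has strictly the largest value of $\ell$. Consequently, if the sum (10) vanishes, its reduced triple satisfies
$$|G_{abc}|\le\tau K,\qquad\text{where }K=\sum_{\mu(a',b',c')<d'}\sigma^{-a'-c'}.\tag{11}$$
The constant $K$ depends only on $d$, $D$ and $\sigma$.

If $\pi G=0$, then (11) applies to every triple $(0,b,c)$ with $b<D$ and $c<d$. Since $p_0(z^c)\le1$ for all $c$, and $p_0(z^c)=0$ for $c\ge d$, we get
$$p_0(\alpha G)\le\sum_{c<d}\sum_{b\ge0}r^b|G_{0bc}|\le dD\tau K+\frac{d\,\sigma^{-d}\,r^D}{1-r}.$$
If $\pi G\in T^{dD}S$, then (11) applies to every triple $(a,b,0)$ with $a<d$ and $b<D$. In the same way,
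$$p_0(\beta G)\le\sum_{a<d}\sum_{b\ge0}r^b|G_{ab0}|\le dD\tau K+\frac{d\,\sigma^{-d}\,r^D}{1-r}.$$
Choose $D$ so that the last term is at most $\delta/2$. Then choose $\tau$ so that $dD\tau K\le\delta/2$. This proves the Claim.

### Step 3. The new ladder

Put $\theta=\pi\iota:\mathcal P\to S$. Since $\theta z=T+\tau^{-D-1}T^{dD}$ and $dD\ge2$, each $\theta z^j$ equals $T^j$ plus terms of higher order. Hence $\theta$ is onto, $\ker\theta=z^{d'}\mathcal P$, and $\theta(z\mathcal P)=TS$. Define
$$p'_k(f)=\inf\{q_k(F):\ F\in\mathcal Q,\ \pi F=\theta f\}.$$

These seminorms are admissible by Lemma 3, and they decrease with $k$. By (10) and Cauchy's estimates, every coefficient of $\pi F$ is bounded by a constant multiple of $w(F)$. As $w\le q_k$, the kernel of $p'_k$ is exactly $\ker\theta$. By (2) and (3),
$$p'_k(z)\le\max\{p_k(z),2\sigma\}\le2^{-k}.$$
So $(p'_k)_{k\le n}$ is a ladder of order $d'$.

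### Step 4. Verification

**(a)** Let $f\in\mathcal F$. By (2) and (4), $p'_0(f)\le p_0(f)+\varepsilon$.

For the reverse inequality, suppose $\pi F=\theta f$. Applying (8) to $G=F-\iota f$ gives
$$p_0(f)\le p_0(\alpha F)+p_0(\alpha G)\le q_0(F)+\delta\big(q_0(F)+w(\iota f)\big).$$
Take the infimum over $F$, and use the upper bound just proved, (4) and (6):
$$p_0(f)\le p'_0(f)+2\delta\big(p_0(f)+\varepsilon\big)\le p'_0(f)+\varepsilon.$$

**(b)** Suppose $p_0\le Lp_k$. Then $p_N\le Lp_{\max(k,N)}$. This is trivial if $k\le N$, and otherwise it follows from $p_N\le p_0$. Hence $q_0\le Lq_k$, and this inequality passes to the quotient seminorms.

**(c)** Let $(h,k,\rho,C)\in\mathcal R$ and suppose $p'_k(x-h)<\rho$. Choose $X\in\mathcal Q$ with
$$\pi X=\theta x,\qquad q_k(X-\iota h)<\rho.$$
Then $p_k(\alpha X-h)<\rho$. Since the old ladder meets the requirement, there is $y_1\in z\mathcal P$ of degree less than $d$ with
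$$p_0(y_1)\le C,\qquad p_0\big((\alpha X)y_1-z\big)\le2^{1-k}.$$
There is also $y_2\in z\mathcal P$ of degree less than $d$ with
$$p_0(y_2)\le C,\qquad p_N\big((\beta X)y_2-z\big)\le2^{1-k}.$$
To see this, consider two cases.

- If $N\le k$, then $p_k(\beta X-h)<\rho$. Apply the requirement again and use $p_N\le p_0$.
- If $N>k$, take $y_2=0$ and use $p_N(z)\le2^{-N}$.

Put $Y=y_1(u)+y_2(t)$. Since $y_1(0)=y_2(0)=0$, we have $\alpha Y=y_1$ and $\beta Y=y_2$. Also $w(Y)\le2\gamma C\le C$, so $q_0(Y)\le C$. By (5),
$$w(XY-\iota z)\le\big(\rho+w(\iota h)\big)\,2\gamma C+2\sigma\le2^{1-k}.$$
Together with the estimates for $y_1$ and $y_2$, this gives $q_0(XY-\iota z)\le2^{1-k}$.

Since $\pi Y\in TS$, there is $y\in z\mathcal P$ with $\theta y=\pi Y$. It satisfies $p'_0(y)\le C$ and $p'_0(xy-z)\le2^{1-k}$.

**(d)** We may assume $\rho_*>0$. Let $x\in\mathcal P$ satisfy $p'_N(x-g)\le\rho_*$. Choose $X\in\mathcal Q$ with $\pi X=\theta x$ and $q_N(X-\iota g)<\frac32\rho_*$. Then
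$$p_0(\beta X)\ge p_N(\beta X)>p_N(g)-\tfrac32\rho_*=\tfrac12\rho_*.$$
On the other hand, (7) gives $\delta\,w(X)\le\frac12\rho_*$. By (9), it follows that $\theta x\notin T^{dD}S$.

Thus $\theta x$ is $T^j$ times a unit of $S$, for some $j<dD$. Hence $\pi u\in(\theta x)\,TS$, and there is $y\in z\mathcal P$ with $\theta(xy)=\pi u$. Then $\theta(xy-z)=-\pi t$, so
$$p'_0(xy-z)\le q_0(t)=\max\{p_N(z),\sigma\}\le2^{-N}.$$

We have shown that the open sets $\{x:p'_0(xy-z)<2^{1-N}\}$, for $y\in z\mathcal P$, cover the ball $\{x:p'_N(x-g)\le\rho_*\}$ in the finite-dimensional space $\mathcal P/z^{d'}\mathcal P$. This ball is compact, so finitely many $y$ suffice. Take $C_*$ larger than $p'_0(y)$ for each of them.

**(e)** Choose $e\in z\mathcal P$ with $\theta e=\pi v$. Then $p'_0(e)\le q_0(v)=1$, and
$$p'_0(ez-z)\le q_0\big((v-1)(t+u)\big)\le\max\{(1-r)p_0(z),\,4\sigma\}\le\varepsilon.$$

This proves Proposition 5. ∎

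## 4. Proof of Theorem 1

### The induction

Fix a sequence $(g_n,N_n)_{n\ge0}$ with $0\le N_n\le n$, in which every pair $(g,N)$ with $g\in\mathbb Q(i)[z]$ and $N\ge0$ occurs infinitely often.

We construct ladders $(p_{n,k})_{k\le n}$ of order $d_n$, finite sets $\mathcal R_n$ of requirements that they meet, and constants $L_n\ge1$. Write $|f|_n=p_{n,0}(f)$.

Start with $d_0=2$, $L_0=1$, $\mathcal R_0=\emptyset$ and
$$|f|_0=\inf\Big\{\max_{|\lambda|\le1}|\tilde f(\lambda)|:\ \tilde f\in f+z^2\mathcal P\Big\}.$$
This seminorm is admissible, and it dominates $|f(0)|$ and $|f'(0)|$. So it is a ladder of height $0$ and order $2$, with $|z|_0=1$.

Given stage $n$, let $\mathcal X_n$ be the set of polynomials of degree at most $n+1$ whose coefficients have modulus at most $n+1$. With $\mathcal F_{-1}=\emptyset$, put
$$\mathcal Y_n=\{y\in z\mathcal P:\ \deg y<d_n,\ |y|_n\le n\},$$
$$\mathcal F_n=\mathcal F_{n-1}\cup\mathcal X_n\cup\mathcal Y_n\cup\{xy-z:\ x\in\mathcal X_n,\ y\in\mathcal Y_n\}.$$
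These sets are bounded. Apply Proposition 5 with $\mathcal R_n$, $N_n$, $g_n$, $\mathcal F_n$ and $\varepsilon=2^{-n-2}$. Extend the resulting ladder by Lemma 4 to obtain $(p_{n+1,k})_{k\le n+1}$.

Let $\mathcal R_{n+1}$ consist of $\mathcal R_n$ and the new requirement from (d). By finite dimensionality, choose $L_{n+1}\ge1$ with $p_{n+1,0}\le L_{n+1}\,p_{n+1,n+1}$. This completes the induction.

By (b), each constant $L_k$ remains valid at all later stages:
$$p_{n,k}(f)\le|f|_n\le L_k\,p_{n,k}(f)\qquad(n\ge k,\ f\in\mathcal P).\tag{12}$$

### The limit algebra

The sets $\mathcal F_n$ increase and exhaust $\mathcal P$. By (a), the limit $\|f\|=\lim_n|f|_n$ exists for every $f\in\mathcal P$, and
$$\big|\,\|f\|-|f|_n\,\big|\le2^{-n-1}\qquad(f\in\mathcal F_n).\tag{13}$$
The seminorm $\|\cdot\|$ is admissible by Lemma 3. Since $z\in\mathcal F_0$, we have $\|z\|\ge\frac12$.

Let $B$ be the completion of $\mathcal P/\ker\|\cdot\|$. It is a commutative unital Banach algebra, and its norm is admissible by density. We use the same notation for polynomials and their images in $B$.

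By (1), evaluation at $0$ extends to a character of $B$. Its kernel is
$$A=\overline{z\mathcal P}.$$
This is a nonzero closed ideal of $B$, and it is generated by $z$ as a Banach algebra.

**Lemma 6.** *For every nonzero $x\in B$, we have $z\in\overline{xA}$.*

*Proof.* Assume $\|x\|=1$ and fix $k\ge0$. Choose $g\in\mathbb Q(i)[z]$ with
$$\|x-g\|<\frac1{4L_k}.$$
Then $\|g\|>\frac34$, so there is $n$ with $(g_n,N_n)=(g,k)$ and $|g|_n\ge\frac12$. Note that $n\ge k$.

The requirement added in passing from stage $n$ to stage $n+1$ has the form $(g,k,\rho,C)$. By (12),
$$\rho=\tfrac12p_{n,k}(g)\ge\frac1{4L_k}>\|x-g\|.$$
Every later ladder meets this requirement, with the same constant $C$.

Choose $f\in\mathcal P$ so close to $x$ that
$$\|f-g\|<\rho,\qquad(C+1)\|x-f\|\le2^{-k}.$$
Next choose $m>n$ so large that $m\ge C$, $f\in\mathcal X_m$ and $|f-g|_m<\rho$. Then $p_{m,k}(f-g)<\rho$. So there is $y\in z\mathcal P$, of degree less than $d_m$, with
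$$|y|_m\le C,\qquad|fy-z|_m\le2^{1-k}.$$
Now $y\in\mathcal Y_m$, so both $y$ and $fy-z$ belong to $\mathcal F_m$. By (13), $\|y\|\le C+1$ and $\|fy-z\|\le3\cdot2^{-k}$. Therefore
$$\|xy-z\|\le\|x-f\|\,\|y\|+\|fy-z\|\le4\cdot2^{-k}.$$
Since $y\in A$ and $k$ was arbitrary, the lemma follows. ∎

### The four properties

**Part 1.** Let $x\in B$ be nonzero. The set $\overline{xA}$ is a closed subspace of $A$. It is invariant under multiplication by $z$, and it contains $z$ by Lemma 6. Hence $\overline{xA}=A$. In particular $A^2\ne0$, and every nonzero closed ideal of $A$ equals $A$.

**Part 2.** By (12), $|z^j|_n\le L_k2^{-kj}$ for $n\ge k$. So $\|z^j\|\le L_k2^{-kj}$ for all $j$ and $k$, and $z$ is quasinilpotent. Every character of $B$ therefore vanishes on $A$, so $A$ is radical.

Suppose $x,x'\in B$ are nonzero and $xx'=0$. Then $x'$ annihilates $\overline{xA}=A$, which contradicts $\overline{x'A}=A\ne0$. So $B$ has no zero divisors. In particular $z$ is not nilpotent. A quasinilpotent element of a finite-dimensional algebra is nilpotent, so $A$ is infinite-dimensional.

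**Part 3.** Let $e_n$ be the polynomial given by (e) in passing from stage $n$ to stage $n+1$, reduced modulo $z^{d_{n+1}}$. Then $e_n\in\mathcal Y_{n+1}$, so $e_n$ and $ze_n-z$ lie in $\mathcal F_{n+1}$. By (13),
$$\|e_n\|\le1+2^{-n-2},\qquad\|e_nz-z\|\le2^{-n-1}.$$
Hence $e_na\to a$ for all $a\in z\mathcal P$, and by boundedness for all $a\in A$. The elements $e_n/(1+2^{-n-2})$ form an approximate identity of norm at most $1$.

**Part 4.** We use Craw's argument; see [6]. Let $(x_j)$ be a dense sequence in the open unit ball of $B$. Let $\mathcal U$ be the uniform algebra generated by the coordinate functions on $\overline{\mathbb D}^{\mathbb N}$, the countable product of closed unit discs.

By admissibility, the map $P\mapsto P(x_1,x_2,\dots)$ extends to a contractive homomorphism $\Phi:\mathcal U\to B$. The image of the unit ball of $\mathcal U$ is dense in the unit ball of $B$. By the usual successive approximation argument, $\Phi$ induces an isometric isomorphism $\mathcal U/\ker\Phi\cong B$.

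Cole's theorem [2, §50] states that a quotient of a uniform algebra by a closed ideal is isometrically isomorphic to a closed algebra of operators on a Hilbert space. It applies to $B$, and the resulting representation restricts to $A$.

This completes the proof of Theorem 1. ∎

## 5. Proof of Corollary 2

We use the Cohen–Hewitt factorization theorem [2, §11]. It states that if a Banach algebra $A$ has a bounded approximate identity, and $M$ is a Banach left $A$-module in which $AM$ spans a dense subspace, then every element of $M$ is a product $am$ with $a\in A$ and $m\in M$.

Let $A$ and $B$ be as in Section 4, and let $a\in A$. The theorem with $M=A$ gives $a=bc$. With $M=A\oplus A$ it gives $(b,c)=a'(b',c')$. Thus $a=(a')^2b'c'$.

Starting from $a_0=z$, we obtain nonzero elements $a_n,b_n\in A$ with
$$a_n=a_{n+1}^2b_n,\qquad\|b_n\|\le1,\qquad\|a_{n+1}b_n\|\le1.$$
The two bounds are arranged at each step by replacing $(a_{n+1},b_n)$ with $(\lambda a_{n+1},\lambda^{-2}b_n)$ for large $\lambda>0$.

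For $x\in B$, put $\nu_n(x)=\|a_nx\|$. These are norms, because $B$ has no zero divisors. They satisfy
$$\nu_n\le\nu_{n+1},\qquad\nu_n(xy)\le\nu_{n+1}(x)\,\nu_{n+1}(y).$$
The completion $E$ of $B$ with respect to $(\nu_n)$ is therefore a commutative unital $B_0$-algebra. The inclusion $B\to E$ is continuous and injective, so $E$ is infinite-dimensional.

If $x_j\in B$ and $x_j\to x$ in $E$, then $(a_nx_j)_j$ is a Cauchy sequence in $A$. Hence, for every $x\in E$,
$$a_nx\in A\qquad\text{and}\qquad\|a_nx\|=\nu_n(x).$$

Let $J$ be a nonzero closed ideal of $E$. Choose $x\in J$ and $n$ with $\nu_n(x)\ne0$. Then $a_nx$ is a nonzero element of $J\cap A$, which is a closed ideal of the Banach algebra $A$. By Theorem 1, $A\subset J$.

Finally, let $(e_j)$ be the approximate identity of $A$. For every $n$,
$$\nu_n(e_j-1)=\|e_ja_n-a_n\|\to0\qquad(j\to\infty).$$
So $1\in J$, and $J=E$. ∎
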